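\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\AC}{\mathsf{AC}}
\newcommand{\ZO}{\{0,1\}}
\newcommand{\F}{\mathbb F}
\newcommand{\Sum}{\mathsf{Sum}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\one}{\mathbf 1}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\cl}{\mathrm{cl}}

\title{Bounded-depth proofs cannot count monomials:\\
an unconditional barrier to proving\\ the Razborov--Smolensky bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
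\maketitle

\begin{abstract}
Razborov and Rudich showed that no $\AC_0$-natural proof gives a lower bound against circuits with parity gates. This leaves room for arguments that use only constant-depth concepts and are not natural. Such arguments are modelled by bounded-depth Frege proofs of the statement that a given truth table has no small circuit.

We show that these proofs cannot establish the Razborov--Smolensky theorem, even for circuits of depth two. Consider the CNF stating that $f:\ZO^n\to\ZO$ is a sum modulo $2$ of $s$ monomials, added along a balanced tree. For every $f$, its depth-$d$ refutations have size at least $\exp\exp((\log s)^{\Omega_d(1)})$, provided that $\log s$ exceeds a power of $\log n$ that depends on $d$. This remains true when counting axioms for all odd moduli are added. The same bound follows for $\AC_0[2]$ circuits of any depth and for larger circuit classes.

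The proof localizes a derandomized Switching Lemma, following the recent barrier of Loff, Sherif, Talebanfard and Ugazio. The restriction that simplifies the proof is generated by low-degree polynomials, so it fits inside the coefficients of the depth-two circuit that the proof is trying to rule out.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{The frontier for circuits with parity gates.}
Razborov \cite{Raz87} and Smolensky \cite{Smo87} proved that Majority requires size $2^{\Omega(n^{1/2D})}$ on depth-$D$ circuits with AND, OR and parity gates. Their argument ends in linear algebra, and there is evidence that constant-depth tools cannot replace this step. Lower bounds from the Switching Lemma \cite{Has86} come with an $\AC_0$ test that accepts most truth tables and rejects all easy ones. No such test exists against $\AC_0[2]$ \cite{RR97}. Loff, Sherif, Talebanfard and Ugazio \cite{LSTU26} recently showed that such tests also cannot go far beyond the known bounds for $\AC_0$ itself.

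These barriers apply only to arguments that yield a test. They say nothing about an argument that relies on special features of one function.

\paragraph{Lower bounds as propositional formulas.}
Proof complexity offers a way to cover those arguments too. Given a truth table $f$, write a CNF of size $2^{O(n)}$ saying that some circuit of size $s$ computes $f$. A lower bound for $f$ is a refutation of this CNF. If every line of the refutation is a formula of constant depth, it is a \emph{bounded-depth Frege} refutation. No largeness condition is imposed, and the refutation may be tailored to $f$.

Razborov proved that these formulas are hard for resolution over $k$-DNFs with small $k$ \cite{Raz15}. In November 2026, Khaniki, Pich and Sokolov \cite{KPS26} described this as the strongest known result. They noted that no lower bound is known in bounded-depth Frege, even when the formula speaks of unrestricted circuits.

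For unrestricted circuits and explicit $f$, we do not know how to refute the formula in any system. We ask the sharper question of whether bounded-depth reasoning already fails on lower bounds that we \emph{do} know.

\begin{question}\label{q:main}
Does the Razborov--Smolensky theorem have bounded-depth Frege proofs of size quasipolynomial in $2^n$? Does any function have such proofs of an exponential lower bound against $\AC_0[2]$?
\end{question}

Weakening the circuit class makes the lower bound easier to prove, so a negative answer is harder to obtain than the corresponding statement for unrestricted circuits.

\paragraph{Main result.}
We answer both parts negatively, using only a parity of AND gates. Lower bounds for this class are elementary. Every function has a unique multilinear polynomial over $\F_2$, and the one for OR has $2^n-1$ monomials.

\begin{theorem}[informal, see Corollary~\ref{cor:sum}]\label{thm:intro}
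Let $t\ge n$ and $\log s\ge (Cd\log t)^{5^d}$, where $C$ is a constant. There is no function $f$ for which depth-$d$ Frege proves, in size $2^t$, that $f$ is not a sum of $s$ monomials. This holds even with counting axioms for all odd moduli.
\end{theorem}

For example, if $s=2^{n^{\varepsilon}}$ then every constant-depth proof has size $2^{2^{n^{\Omega(1)}}}$. The depth of the circuit stays at two however large $d$ is. The same bound follows for every depth of $\AC_0[2]$, and for formulas and unrestricted circuits (Corollary~\ref{cor:classes}). As a by-product, this gives the lower bound asked for in \cite{KPS26}, for all $s\ge 2^{(\log n)^{\omega(1)}}$.

The theorem has two limitations. It does not cover barely superpolynomial $s$. Also, a CNF can only describe a wide parity gate through its partial sums, and we take these along a balanced binary tree. The result extends to encodings that let the circuit choose the bracketing, but we do not prove it for left-to-right summation.

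\paragraph{From a localized generator to a localized restriction.}
The usual way to bound the size of a bounded-depth proof is to apply a random restriction that simplifies the proof and leaves a smaller copy of the formula. Our formula has one tree of partial sums for each of the $2^n$ inputs. In each tree we keep a sparse random subtree alive, and we cover the whole tree with random masks.

The subtrees and masks cannot be independent across inputs, because they must all come from the same $s$ coefficients. Here we use the key idea of \cite{LSTU26}. The derandomized Switching Lemma of Trevisan and Xue \cite{TX13} needs only bounded independence, and this can be generated inside a fixed weak circuit class, whatever the depth of the adversary. We generate it with low-degree polynomials.

There is one further obstacle. A natural property sees only the output of a generator, whereas a proof also sees its seed and all its intermediate values. We therefore split each secret polynomial into more additive shares than a term has literals. Every term misses a share, so a DNF splits into a few parts, none of which learns anything about the subtrees.

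\paragraph{Related work.}
Razborov began the study of formal proofs of circuit lower bounds \cite{Raz95a}, and proved unprovability results for bounded arithmetic under a cryptographic assumption \cite{Raz95b}. Unconditional results are known for polynomial calculus \cite{Raz98,Raz15,GGRT26} and resolution \cite{Raz04a,Raz04b}, and for sum-of-squares on certain functions \cite{AR23}. The closest result for bounded-depth Frege is due to Khaniki \cite{Kha22}, who reduced the pigeonhole principle to formulas about certain Nisan--Wigderson generators. It does not apply to truth-table formulas (see \cite{KPS26}).

Besides \cite{LSTU26,TX13}, we draw on several known ideas. Evaluations come from \cite{Ajt88,KPW95,PBI93}, and the treatment of counting axioms follows \cite{BIKPP96}. Projections that identify the variables along random paths appear in \cite{PRST16,Has21}. Our switching argument adapts Razborov's encoding proof \cite{Raz95a}. Additive sharing against an observer of few wires comes from private circuits \cite{ISW03}. Section~\ref{sec:weak} is a standard argument about designs, in the style of \cite{NW94,ABRW04}.

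\section{Preliminaries}

\subsection{Notation}

Logarithms are in base $2$, and bits are added modulo $2$. We call the elements $u\in\ZO^n$ \emph{rows}. Unless stated otherwise, a \emph{polynomial} is a multilinear polynomial over $\F_2$ in the bits of a row. The nodes of the complete binary tree of height $h$ are the strings of length at most $h$. Its root is $\varnothing$, and a \emph{left child} is a string ending in $0$.

A partial assignment $\pi$ \emph{forces} a Boolean function if the function is $1$ on all total extensions of $\pi$. It \emph{violates} a constraint if it forces its negation. We write $|\pi|$ for the number of assigned variables and $\one_\pi$ for the indicator of the extensions of $\pi$.

\subsection{What is a lower-bound formula?}

\begin{definition}
Let $f:\ZO^n\to\ZO$ and $s=2^h$ with $h\ge1$. For each leaf $v\in\ZO^h$, the CNF $\Sum(f,s)$ has a coefficient $c_v$ and variables $p_{v,1},\dots,p_{v,n}$ that name a monomial. For each row $u$ and node $a\ne\varnothing$ it has a variable $y_{u,a}$, and $y_{u,\varnothing}$ stands for the constant $f(u)$. Its clauses are the prime implicates of the conditions
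\[
y_{u,v}=c_v\wedge\bigwedge_{i:\,u_i=0}\neg p_{v,i}\quad(v\text{ a leaf}),
\qquad
y_{u,a}=y_{u,a0}+y_{u,a1}\quad(|a|<h).
\]
\end{definition}

This CNF is satisfiable exactly when $f$ is a sum of at most $s$ monomials. We mostly work with a version in which the summands are fixed.

\begin{definition}
A \emph{tree system} $\cT$ of height $h\ge1$ labels each leaf $v\in\ZO^h$ with a polynomial $Q_v$. Its \emph{degree} is the largest degree of a label. The set $\Gamma(\cT,f)$ consists of the constraints
\[
y_{u,v}=c_vQ_v(u)\quad(v\text{ a leaf}),
\qquad
y_{u,a}=y_{u,a0}+y_{u,a1}\quad(|a|<h),
\]
for all rows $u$, where again $y_{u,\varnothing}=f(u)$. Each constraint has at most three variables.
\end{definition}

\subsection{Bounded-depth Frege and counting axioms}

Fix a Frege system over $0$, $\neg$ and binary $\vee$, given by finitely many sound schematic rules. Every disjunction is a bracketing of formulas that are not disjunctions, which we call its \emph{disjuncts}. Variables and $0$ have depth $0$, negation does not change depth, and a disjunction has depth one more than its deepest disjunct.

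A \emph{refutation} of a CNF derives $0$ from its clauses. Its \emph{depth} is the largest depth of a line, and its \emph{size} is the number of distinct subformulas.

Throughout, refutations may also use the following \emph{counting axioms}. Let $q\ge3$ be odd, and let $\nu>q$ not be divisible by $q$. Let $E,E'$ range over the $q$-element subsets of $[\nu]$. For any formulas $\phi_E$, the axiom is
\begin{equation}\label{eq:count}
\bigvee_{i\in[\nu]}\neg\bigvee_{E\ni i}\phi_E
\ \vee
\bigvee_{E\ne E',\ E\cap E'\ne\emptyset}\neg(\neg\phi_E\vee\neg\phi_{E'}).
\end{equation}
It says that $[\nu]$ cannot be partitioned into sets of size $q$.

\subsection{Evaluations}

\begin{definition}
Let $\Gamma$ be a set of constraints and $\cA$ a set of Boolean functions of its variables. We write $\Gamma\vdash_k\cA$ if there is a decision tree of depth at most $k$ in which every branch forces a member of $\cA$ or violates a constraint of $\Gamma$.

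A \emph{projection} $\rho$ from $\Gamma'$ to $\Gamma$ sends each variable of $\Gamma'$ to a constant or a literal of $\Gamma$. Every constraint of $\Gamma'$ must become identically true or become a constraint of $\Gamma$.
\end{definition}

\begin{definition}
Let $\Pi$ be a refutation of a CNF $\Phi$. A \emph{$(k,r)$-evaluation} of $\Pi$ over $\Gamma$ assigns a function $\phi^*$, of decision-tree depth at most $k$, to each literal of $\Phi$ and to each subformula $\phi$ of $\Pi$ of depth at most $r$. We require:
\begin{enumerate}
\item[(E1)] $0^*=0$ and $(\neg\phi)^*=\neg\phi^*$.
\item[(E2)] For each clause $\ell_1\vee\dots\vee\ell_j$ of $\Phi$, we have $\Gamma\vdash_k\{\ell_1^*,\dots,\ell_j^*\}$.
\item[(E3)] If $\phi$ has disjuncts $\phi_1,\dots,\phi_j$, then $\Gamma\vdash_k\{\neg\phi^*,\phi_1^*,\dots,\phi_j^*\}$, and $\Gamma\vdash_k\{\neg\phi_i^*,\phi^*\}$ for each $i$.
\end{enumerate}
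A \emph{$k$-interpretation} of $\Phi$ in $\Gamma$ is such an assignment for the literals of $\Phi$ alone, satisfying (E1) and (E2). It extends to a $(k,0)$-evaluation by sending all other variables to $0$.
\end{definition}

The following routine facts are proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:basic}
\leavevmode
\begin{enumerate}
\item (Cut) If $\Gamma\vdash_k\cA\cup\cB$, and $\Gamma\vdash_{k'}\cA\cup\{\neg\beta\}$ for every $\beta\in\cB$, then $\Gamma\vdash_{k+k'}\cA$.
\item (Projection) Composing a $(k,r)$-evaluation over $\Gamma'$ with a projection from $\Gamma'$ to $\Gamma$ gives a $(k,r)$-evaluation over $\Gamma$.
\item (Regrouping) If a disjunction $\phi$ is a bracketing of arbitrary subformulas $\phi_1,\dots,\phi_j$, then (E3) holds for them with $2k$ in place of $k$.
\end{enumerate}
\end{proposition}

\subsection{Bounded independence}

Random variables are \emph{$K$-wise independent} if any $K$ or fewer of them are independent and uniform. The values of a uniformly random polynomial of degree at most $\kappa$ are $2^\kappa$-wise independent. Indeed, for $\kappa<n$ the dual of the Reed--Muller code has distance $2^{\kappa+1}$, and for $\kappa\ge n$ the values are fully independent.

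\begin{theorem}[Bazzi \cite{Baz09}, see also \cite{Raz09}]\label{thm:bazzi}
There is a constant $c$ such that the following holds for $M\ge2$, $0<\epsilon<1/2$ and $K\ge c\log^2(M/\epsilon)$. The probability that a CNF with at most $M$ clauses is satisfied by $K$-wise independent bits is within $\epsilon$ of the probability for uniform bits.
\end{theorem}

\section{A weak barrier based on designs}\label{sec:weak}

We first rule out refutations whose lines are already evaluated by shallow decision trees. Let $\mathcal D_e$ be the tree system of height $2e$ whose leaves are the pairs $(\alpha,\gamma)\in\F_{2^e}^2$, with labels
\[
Q_{\alpha,\gamma}(u)=\Big[\ \sum_{i=1}^n u_i\alpha^{i-1}=\gamma\ \Big].
\]
Each label is a conjunction of $e$ affine conditions on $u$, so the degree is at most $e$. Call a leaf $v$ \emph{active} in row $u$ if $Q_v(u)=1$. Every row has $2^e$ active leaves, and two different rows share at most $n-1$ of them.

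\begin{lemma}\label{lem:local}
Let $2^e>n\bar k$ and $\Gamma=\Gamma(\mathcal D_e,f)$. There is a linear functional $\pE$ on the real-valued functions of degree at most $\bar k$ in the variables of $\Gamma$, with $\pE[1]=1$, such that:
\begin{enumerate}
\item if $|\pi|\le\bar k$, then $\pE[\one_\pi]$ is zero or a power of $1/2$;
\item if $|\pi|\le\bar k-3$ and $\pi$ violates a constraint, then $\pE[\one_\pi]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A coefficient vector $c$ determines the value $\sum_{v\text{ below }a}c_vQ_v(u)$ for each variable $y_{u,a}$. Say that row $u$ is \emph{correct} if $\sum_vc_vQ_v(u)=f(u)$. For a set $X$ of at most $\bar k$ variables, choose $c$ uniformly subject to all rows mentioned in $X$ being correct. Let $\mu_X$ be the resulting distribution on $X$.

Suppose we add to $X$ a variable from a new row $u$. Since $2^e>n|X|$, some leaf $v$ is active in $u$, is inactive in all rows mentioned in $X$, and has $c_v\notin X$. Flipping $c_v$ changes whether $u$ is correct. It changes neither the values on $X$ nor the correctness of the old rows. So the new condition is satisfiable and does not affect the distribution on $X$.

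By induction, the $\mu_X$ are well defined and agree on common marginals. Define $\pE$ on a multilinear monomial as its expectation under $\mu_X$, and extend linearly. The first item holds because $\mu_X$ is uniform on an affine subspace. For the second, add the variables of the violated constraint to the domain of $\pi$. The row of that constraint is then mentioned, so the constraint holds with probability $1$.
\end{proof}

\begin{theorem}\label{thm:weak}
There is a constant $B$, depending only on the Frege system, such that the following holds. If $k\ge1$ and $2^e>nBk$, then no depth-$d$ refutation of any CNF has a $(k,d)$-evaluation over $\Gamma(\mathcal D_e,f)$.
\end{theorem}

\begin{proof}
Take $B\ge16$ so that every rule has at most $B-6$ subformulas, and apply Lemma~\ref{lem:local} with $\bar k=Bk$. Call $\pi$ \emph{consistent} if $\pE[\one_\pi]>0$. Subassignments of consistent assignments are consistent. A consistent $\pi$ also has a consistent extension along some branch of any decision tree that keeps its size at most $\bar k$. Hence:
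\begin{itemize}
\item[($*$)] If $\pi$ is consistent, $\Gamma\vdash_{k'}\cA$ and $|\pi|+k'\le\bar k-3$, then $\pi$ does not force the negations of all members of $\cA$.
\end{itemize}

Suppose an evaluation exists. Call a line $\phi$ \emph{valid} if no consistent $\pi$ with $|\pi|\le k$ forces $\neg\phi^*$. The line $0$ is not valid. We reach a contradiction by showing that every line is valid.

\emph{Clauses.} For a clause $\phi$, conditions (E2) and (E3) and a cut give $\Gamma\vdash_{2k}\{\phi^*\}$. So $\phi$ is valid by ($*$).

\emph{Rules.} Suppose $\pi$ shows that the conclusion of an inference is not valid. Extend $\pi$ consistently along the decision trees of the instances of all subformulas of the rule. The extension has size at most $(B-5)k$ and gives each of these subformulas a truth value. The values respect $0$ and $\neg$ by (E1), and they respect $\vee$ by regrouping and ($*$). Since the rule is sound, some premise has value $0$. The branch taken in its decision tree shows that this premise is not valid.

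\emph{Counting axioms.} Let $\theta$ be the formula (\ref{eq:count}), and suppose $\pi$ shows that it is not valid. Regrouping and cut give
\[
\Gamma\vdash_{4k}\{\theta^*\}\cup\{\phi_E^*:E\ni i\}
\qquad\text{and}\qquad
\Gamma\vdash_{4k}\{\theta^*,\neg\phi_E^*,\neg\phi_{E'}^*\},
\]
for every $i$ and all distinct intersecting $E,E'$.

Fix $i$ and extend $\pi$ along the first tree. Every consistent extension $\pi'$ obtained in this way forces $\phi_E^*$ for some $E\ni i$. For any other $E'\ni i$, the second statement and ($*$) show that no accepting branch of the tree for $\phi_{E'}^*$ extends $\pi'$ consistently. Thus
\[
\sum_{E\ni i}\pE[\one_{\pi'}\phi_E^*]=\pE[\one_{\pi'}].
\]
If $\pi'$ is inconsistent, both sides are zero. Summing over $\pi'$ and then over $i$ gives
\[
q\sum_E\pE[\one_\pi\phi_E^*]=\nu\,\pE[\one_\pi].
\]
The sum on the left is a dyadic rational, and $\pE[\one_\pi]$ is a power of $1/2$. As $q$ is odd, it must divide $\nu$, a contradiction.
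\end{proof}

\section{A stronger barrier based on a derandomized Switching Lemma}

We now show how to produce an evaluation from a short refutation, one level of depth at a time. Each level uses the following lemma.

\begin{lemma}[Depth reduction]\label{lem:main}
Let $\lambda$ be a sufficiently large integer. Let $n\le2^\lambda$, $1\le w\le2^\lambda$ and $\lambda^5\le t\le2^\lambda$. Let $\cT$ be a tree system of height and degree at most $\lambda$. There is a tree system $\cT'$, depending only on $n$, $\lambda$ and the height of $\cT$, with the following properties.
\begin{enumerate}
\item Its labels are monomials, and its height and degree are at most $\lambda^5$.
\item Let $f'$ be any function, and take any family of at most $2^t$ DNFs of width at most $w$ in the variables of $\Gamma'=\Gamma(\cT',f')$. Put $k=6wt^2$. There are a function $f$ and a projection $\rho$ from $\Gamma'$ to $\Gamma=\Gamma(\cT,f)$ such that every DNF $F$ in the family has a function $F^*$, of decision-tree depth at most $k$, satisfying
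\[
\Gamma\vdash_k\{\neg F^*\}\cup\{T\circ\rho: T\in F\}
\quad\text{and}\quad
\Gamma\vdash_k\{\neg(T\circ\rho),F^*\}\ \text{ for each term }T\in F.
\]
\end{enumerate}
\end{lemma}

The next three subsections prove the lemma. We call $\cT$ the \emph{inner} system and $\cT'$ the \emph{outer} system. The inner height is $h$, and outer variables carry a prime.

\subsection{Construction of the projection}

Set
\[
m=9\lambda,\qquad \kappa=13\lambda,\qquad K=2^\kappa,\qquad \delta'=120\lambda^3,\qquad g=(\lambda+1)\delta'.
\]
There are at most $(n+1)^{\delta'}\le2^g$ monomials of degree at most $\delta'$. List them as $M_i$ for $i\in\ZO^g$, repeating some if necessary. For a coefficient vector $G$, write $\langle G\rangle=\sum_iG(i)M_i$.

\paragraph{The outer tree.}
An outer leaf is a string
\[
\underbrace{r_0\,a_1\,r_1\,a_2\,r_2\cdots a_h\,r_h\,b}_{\beta}\ l\ i,
\]
where the $a_j$ are bits, $r_j,b\in\ZO^m$, $l\in\ZO^{\lambda+1}$ and $i\in\ZO^g$. Its label is $M_i$.

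We call the node $\beta$ a \emph{block}. Blocks lie at depth $H=(h+2)m+h$, and the block $\beta$ \emph{belongs to} the inner leaf $v=a_1\cdots a_h$. An outer variable is \emph{in share $l$} if its node is at or below $\beta l$ for some block $\beta$. The outer height is $h'=H+\lambda+1+g$, which is at most $\lambda^5$ for large $\lambda$.

\paragraph{Routing.}
For each inner node $a$, choose $R_a:\ZO^n\to\ZO^m$ whose bits are uniformly random polynomials of degree at most $\kappa$. For each inner leaf $v$, choose $S_v\in\ZO^m$ uniformly. All these selections are independent. We call the strings $R_a(u)$ and $S_v$ \emph{choices}, and together they form the \emph{routing}. The choices are $K$-wise independent.

In row $u$, each inner node $a$ gets a downward path in the outer tree, called its \emph{track}. The track of $\varnothing$ starts at the outer root. The track of $a$ follows the bits of $R_a(u)$, and then those of $S_a$ if $a$ is a leaf. The tracks of $a0$ and $a1$ start at the two children of the last node on the track of $a$.

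The tracks in a row are disjoint, and their union is closed under taking parents. The track of an inner leaf ends at a block.

For a block $\beta$ as above, define
\[
\Lambda_\beta(u)=Q_v(u)\prod_{j=0}^h\big[R_{a_1\cdots a_j}(u)=r_j\big].
\]
This polynomial has degree at most $\lambda+(h+1)m\kappa\le\delta'$. Its purpose is the identity
\begin{equation}\label{eq:route}
[b=S_v]\,\Lambda_\beta(u)=Q_v(u)\cdot[\text{the track of $v$ in row $u$ ends at }\beta].
\end{equation}

\paragraph{Shares and masks.}
Independently for each block $\beta$, choose:
\begin{itemize}
\item coefficient vectors $\Delta_{\beta,l}$, one for each $l$, uniformly subject to $\langle\sum_l\Delta_{\beta,l}\rangle=\Lambda_\beta$;
\item independent uniform coefficient vectors $G_{\beta,l}$, one for each $l$;
\item an independent uniform bit $Z_\beta$.
\end{itemize}
Define the masks
\[
P_\beta=\sum_l\langle G_{\beta,l}\rangle+Z_\beta\Lambda_\beta,
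\qquad
P_x=\sum_{\beta\text{ at or below }x}P_\beta\quad(|x|\le H),
\]
and let $f=f'+P_\varnothing$.

\paragraph{The projection.}
Introduce an auxiliary variable $\zeta_\beta$ for each block, and set
\[
\rho(\zeta_\beta)=Z_\beta+[b=S_v]\,c_v,
\qquad
\rho(c'_{\beta li})=G_{\beta,l}(i)+\rho(\zeta_\beta)\,\Delta_{\beta,l}(i).
\]
For $|x|>H$, let $\rho(y'_{u,x})$ be the sum of $\rho(c'_{\beta li})M_i(u)$ over the leaves $\beta li$ at or below $x$. For $|x|\le H$, let
\[
\rho(y'_{u,x})=
\begin{cases}
P_x(u)+y_{u,a}&\text{if $x$ is on the track of $a$ in row $u$,}\\
P_x(u)&\text{if $x$ is on no track in row $u$.}
\end{cases}
\]
At the root this gives $P_\varnothing(u)+f(u)=f'(u)$, as it should.

\begin{lemma}\label{lem:proj}
The map $\rho$ is a projection from $\Gamma'$ to $\Gamma$.
\end{lemma}

\begin{proof}
Each image is an affine function of at most one inner variable. The constraints at nodes strictly below the blocks become identically true by definition.

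At a node $x$ strictly above the blocks, the masks cancel. If $x$ is on no track, then neither are its children. If $x$ is on a track and does not end it, then one child is on the same track and the other is on none. In both cases the constraint becomes identically true. If $x$ ends the track of $a$, it becomes $y_{u,a}=y_{u,a0}+y_{u,a1}$.

At a block $\beta$, the images of the two children sum to $P_\beta(u)+c_v[b=S_v]\Lambda_\beta(u)$. By (\ref{eq:route}), the constraint becomes $y_{u,v}=c_vQ_v(u)$ if the track of $v$ ends at $\beta$. Otherwise it becomes identically true.
\end{proof}

\subsection{Hiding one share}

The \emph{coordinates} are the variables $\zeta_\beta$, together with the variables $y'_{u,x}$ where $x$ is a left child and $|x|\le H$. There are at most $2^{n+h'}$ of them. The image of a coordinate $\xi$ has the form
\[
\rho(\xi)=A(\xi)\qquad\text{or}\qquad\rho(\xi)=A(\xi)+z,
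\]
where $A(\xi)$ is a bit and $z$ is an inner variable. In the second case we say that $\xi$ is in the \emph{support} of $z$. The supports are disjoint and depend only on the routing.

Fix a share index $l^*$. The \emph{view} consists of $G_{\beta,l}$ and $\Delta_{\beta,l}$ for all $\beta$ and all $l\ne l^*$.

\begin{lemma}\label{lem:hide}
\leavevmode
\begin{enumerate}
\item The routing is independent of the view. Given the view and the routing, the bits $A(\xi)$ are $K$-wise independent.
\item For each outer variable $\eta$ not in share $l^*$, the view determines a function $\hat\eta$ of at most $h'$ coordinates with the following property. There are at most $h'$ constraints of $\Gamma$ such that $\rho(\eta)=\hat\eta\circ\rho$ on every assignment that satisfies them.
\end{enumerate}
\end{lemma}

\begin{proof}
For any routing, the vectors $\Delta_{\beta,l}$ with $l\ne l^*$ are independent and uniform. So the view is independent of the routing.

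Condition on both. The bits $A(\zeta_\beta)=Z_\beta$ are still independent and uniform. Condition on these as well. Thanks to the summands $\langle G_{\beta,l^*}\rangle$, the $P_\beta$ are independent uniform polynomials of degree at most $\delta'$.

The map from $(P_\beta)_\beta$ to the tuple consisting of $P_\varnothing$ and the $P_x$ for left children $x$ is a linear bijection. So these $P_x$ remain independent and uniform when we also fix $P_\varnothing$, and hence $f$. Now $A(y'_{u,x})$ equals $P_x(u)$ plus a fixed bit. Since $\delta'\ge\kappa$, the first item follows.

For the second item there are three cases.
\begin{itemize}
\item The node of $\eta$ is strictly below a block $\beta$ and is not an ancestor of $\beta l^*$. Then $\rho(\eta)$ is an affine function of $\rho(\zeta_\beta)$, with coefficients determined by the view.

\item We have $\eta=y'_{u,x}$ with $|x|\le H$. As long as the current node is a right child, use the outer constraint at its parent to replace it by its parent plus its left sibling. This stops at a left child or at the constant $f'(u)$. It uses at most $H$ coordinates and $H$ constraints.

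\item We have $\eta=y'_{u,x}$ with $x$ strictly between $\beta$ and $\beta l^*$. Then at most $\lambda$ outer constraints express $\eta$ as $y'_{u,\beta}$ plus the siblings of the nodes on the path from $\beta$ to $x$. The second case covers $y'_{u,\beta}$, and the first covers the siblings.
\end{itemize}
By Lemma~\ref{lem:proj}, the image of each outer constraint used here is identically true or is a constraint of $\Gamma$.
\end{proof}

\subsection{The switching argument}

The position of a coordinate determines the only inner variable whose support can contain it. We call this variable its \emph{owner}. The owner of $\zeta_\beta$ is $c_v$, where $\beta$ belongs to $v$. The owner of $y'_{u,x}$ is $y_{u,a}$, where $a$ consists of the bits $a_1a_2\cdots$ that occur in $x$. If $a=\varnothing$ there is no owner.

For each inner variable $z$ we define three objects.
\begin{itemize}
\item The set $\dep(z)$ of choices that determine its support. For $c_v$ this is $\{S_v\}$. For $y_{u,a}$ it consists of $R_{a'}(u)$ for all prefixes $a'$ of $a$, including $a$ itself, together with $S_a$ if $a$ is a leaf. Thus $|\dep(z)|\le h+2$.

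\item Its \emph{guard}, which is a member of $\dep(z)$. The guard of $c_v$ is $S_v$. The guard of $y_{u,a}$ is $R_{a^-}(u)$, where $a^-$ is the parent of $a$. A given coordinate can lie in the support of its owner for only one value of the owner's guard. Each choice guards at most two variables.

\item Its \emph{closure} $\cl(z)$, the set of variables whose guards lie in $\dep(z)$. It contains $z$ and has at most $2h+4$ elements.
\end{itemize}

\begin{lemma}[Derandomized switching]\label{lem:switch}
Fix the view, and let $\hat F$ be a DNF of width at most $w'=2^{2\lambda}$ in the coordinates. With probability at least $1-3\cdot4^{-t}$, the function $\hat F\circ\rho$ has a decision tree of depth at most $(2h+4)t$ in which every accepting branch forces $T\circ\rho$ for some term $T\in\hat F$.
\end{lemma}

\begin{proof}
Remove repeated terms. At most $(2^{n+h'+1}+1)^{w'}\le2^{2^{3\lambda+2}}$ terms remain. Fix an order on them.

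\emph{The tree.} The tree proceeds in rounds. It takes the first term $T$ for which the answers so far do not force $T\circ\rho$ to be $0$, and rejects if there is none. Call a variable \emph{new} if it has not been queried and its support meets $T$. If there is no new variable, the answers force $T\circ\rho$ and the tree accepts. Otherwise it queries the closures of all new variables and starts another round.

The tree computes $\hat F\circ\rho$. It has the required depth unless some branch accumulates at least $t$ new variables. Call this event \emph{failure}.

\emph{Failure yields a witness.} Take such a branch, and stop after the first round $r$ at which the total number $j$ of new variables is at least $t$. Then $t\le j<t+w'\le2^{2\lambda+1}$. Let $T_1,\dots,T_r$ be the selected terms, and let $N_1,\dots,N_r$ be the sets of new variables. Let $\pi$ be the answers in these rounds, and let $\sigma_i$ be the assignment to $N_i$ that satisfies $T_i\circ\rho$.

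Define inner assignments $z^{(1)},\dots,z^{(r)}$ as follows. The assignment $z^{(i)}$ equals $\sigma_{i'}$ on $N_{i'}$ for every $i'\ge i$. It equals $\pi$ on all other queried variables, and $0$ elsewhere. Let $\omega_i$ be the assignment to the coordinates obtained from $z^{(i)}$ through $\rho$. Then:
\begin{enumerate}
\item[(i)] $T_i$ is the first term satisfied by $\omega_i$. This is because $z^{(i)}$ agrees with $\sigma_i$ and with all answers from before round $i$.
\item[(ii)] $\omega_{i+1}$ is obtained from $\omega_i$ by flipping the supports of those $z\in N_i$ with $\sigma_i(z)\ne\pi(z)$.
\end{enumerate}

We describe the branch by a \emph{record} with one entry for each new variable $z$. The entry contains:
\begin{itemize}
\item the position in its term of one coordinate from the support of $z$;
\item a bit saying whether this is the last entry of its round;
\item a \emph{flip bit} saying whether $z$ is flipped in (ii);
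\item $2h+4$ bits giving the values of $z^{(1)}$ on $\cl(z)$.
\end{itemize}
There are at most $(w'2^{2h+6})^j\le2^{(4\lambda+6)j}$ records with $j$ entries.

For a fixed routing, a \emph{witness} $W$ is a record with $t\le j<t+w'$ entries, together with one term for each of its rounds, that passes the following check in every round:
\begin{quote}
The indicated coordinates have distinct owners and lie in the supports of these owners. No owner lies in the closure of an owner from an earlier round.
\end{quote}
A witness determines $z^{(1)}$, where a variable listed in several closures takes its first listed value. Through (ii), it therefore determines vectors $o_1,\dots,o_r$ such that $\omega_i=A+o_i$. These vectors do not depend on $A$.

Let $E_W$ be the event that, for every $i$, the term $T_i$ is the first one satisfied by $A+o_i$. We have shown that failure implies $E_W$ for some witness $W$.

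\emph{Replacing $A$ by uniform bits.} The event $E_W$ is a CNF in $A$. It has one clause for each $i$ and each term preceding $T_i$, and unit clauses for the literals of each $T_i$. For large $\lambda$, both its number of clauses and the number of witnesses are at most $2^{2^{6\lambda}}$.

Apply Theorem~\ref{thm:bazzi} with $\epsilon=4^{-t}2^{-2^{6\lambda}}$. The independence it requires is $O(2^{12\lambda})\le K$, which Lemma~\ref{lem:hide} provides for every routing. Hence
\begin{equation}\label{eq:fail}
\Pr[\text{failure}]\ \le\ 4^{-t}+\mathop{\mathbb E}_{\text{routing}}\ \sum_W\ \Pr_{A\text{ uniform}}[E_W].
\end{equation}

\emph{Decoding.} Consider a procedure that receives a record and an assignment $\omega$ to the coordinates. In each round it finds the first term satisfied by its current assignment, reads the indicated coordinates, and performs the check above. It then flips the supports of the owners whose flip bit is $1$. It \emph{succeeds} if in every round the term and the indicated positions exist and the check passes.

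Fix the routing and a witness $W$. If $A$ is uniform, so is $A+o_1$. Thus $\Pr[E_W]$ is the probability, over uniform $\omega$, that the procedure selects the terms of $W$ when given the record of $W$. For a fixed record these events are disjoint, and each implies success. So the expectation in (\ref{eq:fail}) is at most the sum, over records, of the probability of success when $\omega$ is uniform and independent of the routing.

Now fix the record and $\omega$. The procedure inspects only the choices in $\dep(z)$ for the owners $z$ that it names. There are at most $j(h+2)\le K$ of these, so we may treat the choices as fully independent.

Suppose a round names $j_i$ distinct owners, all outside the earlier closures. By the definition of closure, none of their guards has been inspected in an earlier round. There are at least $j_i/2$ distinct guards, and each must take one prescribed value. So, given the earlier rounds, the check passes with probability at most $2^{-mj_i/2}$. The success probability is therefore at most $2^{-mj/2}$.

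Since $m=9\lambda$, we conclude for $\lambda\ge16$ that
\[
\Pr[\text{failure}]\le4^{-t}+\sum_{j\ge t}2^{(6-\lambda/2)j}\le3\cdot4^{-t}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
The first item holds by construction. For the second, fix $w+1$ share indices. A term of width at most $w$ contains no variable from at least one of these shares. So we can partition each DNF $F$ into $w+1$ parts $F_l$, where $F_l$ avoids share $l$.

Apply Lemma~\ref{lem:hide} with $l^*=l$. Replace each variable $\eta$ in a term $T\in F_l$ by $\hat\eta$. The result is a function $\hat T$ of at most $wh'\le2^{2\lambda}$ coordinates. There are at most $wh'$ constraints of $\Gamma$ under which $T\circ\rho=\hat T\circ\rho$. Call them the constraints \emph{of} $T$.

Expand each $\hat T$ into a DNF on its coordinates, and let $\hat F_l$ be the disjunction of the results. It is determined by the view for $l$, so Lemma~\ref{lem:switch} applies to it. Since $2^t(w+1)\cdot3\cdot4^{-t}<1$, some outcome of the construction gives shallow trees for all the $\hat F_l$ at once. Fix this outcome and put
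\[
F^*=\bigvee_l\hat F_l\circ\rho.
\]
Running the $w+1$ trees in turn computes $F^*$ in depth at most $(w+1)(2h+4)t\le2wt^2$.

For the first required statement, run these trees. If they all reject, the branch forces $\neg F^*$. Otherwise it forces $\hat T\circ\rho$ for some $T\in F$. Query the at most $3wh'$ variables in the constraints of $T$. Either one of these constraints is violated, or $T\circ\rho$ is forced.

For the second statement, query the variables of $T\circ\rho$ and of the constraints of $T$. If $T\circ\rho=1$ and the constraints hold, then every extension satisfies $\hat T\circ\rho$, and hence $F^*$.

As $h'\le t$, both trees have depth at most $2wt^2+4wt\le6wt^2$.
\end{proof}

\subsection{Consequences for lower-bound proofs}

\begin{theorem}\label{thm:general}
There is a constant $C$, depending only on the Frege system, such that the following holds. Let $d\ge1$ and $t\ge n\ge2$, and suppose that $h^*=(Cd\log t)^{5^d}$ is at most $t$. Then there is a tree system $\cT$ of height at most $h^*$, labelled by monomials, with this property. For every $f$, if a CNF $\Phi$ has a $t$-interpretation in $\Gamma(\cT,f)$, then every depth-$d$ refutation of $\Phi$ has size greater than $2^t$.
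\end{theorem}

\begin{proof}
Put $k_r=t^{3r+1}$, and let $e$ be the least integer with $2^e>nBk_d$. For a large enough $C$, the integer $\lambda_0=\lfloor Cd\log t\rfloor$ is large enough for Lemma~\ref{lem:main} and satisfies $2e\le\lambda_0$ and $k_d\le2^{\lambda_0}$. Let $\lambda_i=\lambda_0^{5^i}$.

Let $\cT_0=\mathcal D_e$, and for $i<d$ let $\cT_{i+1}$ be the outer system for $\cT_i$ with parameter $\lambda_i$. By induction, $\cT_i$ has height and degree at most $\lambda_i$. The lemma applies at each step because $\lambda_i^5\le h^*\le t\le2^{\lambda_i}$. Take $\cT=\cT_d$.

Suppose $\Pi$ is a depth-$d$ refutation of $\Phi$ of size at most $2^t$. We show by induction on $r$ that $\Pi$ has a $(k_r,r)$-evaluation over $\Gamma(\cT_{d-r},f_r)$ for some function $f_r$. The interpretation gives the case $r=0$.

Given the evaluation for $r-1$, put $w=k_{r-1}$. For each disjunction $\phi$ of depth $r$, with disjuncts $\phi_i$, let $F$ be the DNF whose terms are the accepting branches of the trees for the $\phi_i^*$. Apply Lemma~\ref{lem:main} to these DNFs, obtaining $f_r$ and $\rho$. Compose the old evaluation with $\rho$, set $\phi^*=F^*$, and extend to negations by (E1).

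By Proposition~\ref{prop:basic}, only (E3) for the new disjunctions needs checking. Its first half follows from the lemma, because each $T\circ\rho$ implies some $\phi_i^*\circ\rho$. For the second half, simulate the old tree for $\phi_i^*$ through $\rho$. Each branch forces $\neg(\phi_i^*\circ\rho)$ or some $T\circ\rho$. A cut with the lemma's second statement then gives a tree of depth at most $w+6wt^2\le k_r$.

The case $r=d$ contradicts Theorem~\ref{thm:weak}.
\end{proof}

\begin{corollary}\label{cor:sum}
Let $d\ge1$, $t\ge n\ge2$ and $s=2^h$ with $h\ge(Cd\log t)^{5^d}$. For every $f$, every depth-$d$ refutation of $\Sum(f,s)$ has size greater than $2^t$.
\end{corollary}

\begin{proof}
If $h>t$ then $s>2^n$, so the CNF is satisfiable and has no refutation. Otherwise take $\cT$ from Theorem~\ref{thm:general}, and identify it with the leftmost subtree of the same height.

Inside this subtree, fix the $p_{v,i}$ to name the labels of $\cT$. Give the value $f(u)$ to $y_{u,a}$ at the root of the subtree and at its ancestors. Set all remaining variables outside the subtree to $0$. Each clause now contains a true literal, or follows from one constraint of $\Gamma(\cT,f)$ and mentions only its variables. This is a $3$-interpretation.
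\end{proof}

For other circuit classes we use the usual truth-table encoding. It has variables describing the circuit and variables for the value of each gate on each row. Its clauses say that each gate is evaluated correctly and that the output is $f$. A gate of unbounded fan-in has a selector variable for each possible input. A parity gate also has variables for the sums of its selected inputs along a balanced tree.

\begin{corollary}\label{cor:classes}
Fix $d$, and let $2^{(\log n)^{\omega(1)}}\le s\le2^n$. Consider $\AC_0[2]$ circuits of any depth $D\ge2$, or formulas or circuits over the full binary basis. For every $f$, depth-$d$ refutations of the statement that $f$ has size at most $s$ in this class have size $2^{n^{\omega(1)}}$. If $s\ge2^{n^{\Omega(1)}}$, they have size $2^{2^{n^{\Omega(1)}}}$.
\end{corollary}

\begin{proof}
Take the largest $t$ with $(Cd\log t)^{5^d}\le\frac12\log s$. Then $t=n^{\omega(1)}$ in the first case and $t\ge 2^{n^{\Omega(1)}}$ in the second. The system $\cT$ of Theorem~\ref{thm:general} has at most $\sqrt s$ leaves. So each class has a circuit of size $O(n\sqrt s)\le s$ that computes the monomials $Q_v$ and adds up the $c_vQ_v(u)$ along $\cT$.

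Fix the description variables to this circuit, with unused gates made constant. The only exception is that the variables which switch summand $v$ on or off are set to $c_v$. Every gate value and partial sum then becomes a constant or a variable of $\Gamma(\cT,f)$. Each clause contains a true literal or follows from a single constraint, as before. This gives an interpretation of constant depth, and Theorem~\ref{thm:general} applies.
\end{proof}

Taking $f$ to be Majority and $s=2^{n^{1/3D}}$ gives an instance of the Razborov--Smolensky theorem that has no constant-depth proof of quasipolynomial size. This answers Question~\ref{q:main}.

\section{Conclusion}

Constant-depth reasoning cannot prove strong lower bounds for any function once the circuit has a single parity gate on top of its AND gates, and counting modulo odd numbers does not help.

Three problems remain open. The first is to improve the bound of Corollary~\ref{cor:sum} to $2^{s^{\Omega_d(1)}}$. The second is to handle left-to-right summation. There the surviving partial sums of a row form an interval, so they cannot be scattered as our tracks are. The third is to replace the counting axioms by counting \emph{gates}, and to decide whether bounded-depth Frege with $\mathrm{MOD}_3$ gates can prove lower bounds against $\AC_0[2]$.

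\appendix
\section{Deferred proofs}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:basic}]
\emph{Cut.} Run the first tree. On a branch that forces some $\beta\in\cB$, continue with the tree for $\cA\cup\{\neg\beta\}$, skipping queries that have already been answered. No resulting branch can force $\neg\beta$.

\emph{Projection.} Simulate a query to a variable of $\Gamma'$ by at most one query to a variable of $\Gamma$. This does not increase depth. If the original branch forces a function $\alpha$, the simulated branch forces $\alpha\circ\rho$. If the original branch violates a constraint, the simulated branch forces the negation of its image. That image is then not identically true, so it is a constraint of $\Gamma$.

\emph{Regrouping.} Regard a formula that is not a disjunction as its own only disjunct. Then (E3) holds for it, by running its decision tree. The disjuncts of $\phi$ are exactly the disjuncts $\chi$ of the various $\phi_i$.

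Cutting $\{\neg\phi^*\}\cup\{\chi^*\}_\chi$ against the statements $\{\neg\chi^*,\phi_i^*\}$ gives the first half of (E3). Cutting $\{\neg\phi_i^*\}\cup\{\chi^*:\chi\text{ a disjunct of }\phi_i\}$ against the statements $\{\neg\chi^*,\phi^*\}$ gives the second half.
\end{proof}

\end{document}
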